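\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Steady states of a fluid between thermal walls]{Harris' theorem and the steady states\\ of a fluid between thermal walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This note shows that a classical fluid, driven out of equilibrium by the walls of its container, settles into a steady state. The fluid consists of $N$ particles which obey Newton's equations with a pair potential. Noise and dissipation act only at the wall, which re-emits each incoming particle with a random velocity. We prove that there is exactly one absolutely continuous invariant probability measure, and we bound the speed of convergence to it. There is no restriction on $N$, on the density or on the temperature differences. The result holds for every non-trivial smooth pair potential, whatever its sign and range. It also holds for singular potentials, such as those of Lennard-Jones and Coulomb, provided that the wall has a positive thickness, however small.

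The model was studied by Goldstein, Lebowitz and Presutti \cite{GLP}. In 1985, Goldstein, Kipnis and Ianiro \cite{GKI} proved existence, uniqueness and convergence for long-range repulsive potentials, for which the interaction itself pushes the particles towards the wall. To our knowledge, existence has remained open for short-range or attractive forces; see \cite{BLR} for a review of the problem. More is known for networks of oscillators, where the same particles stay attached to the heat baths at all times \cite{EPR,RT,CEHR}. Singular potentials have been treated when every particle carries its own thermostat \cite{HeM,LM}, and the gas without interaction is well understood \cite{AG,BF}.

Our starting point is Harris' theorem in the form given by Hairer and Mattingly \cite{HM}, which asks for a drift condition and a minorization condition. The obstacle to minorization is that a cluster of particles can stay away from the wall, and so from the noise, for an arbitrarily long time. We use the particles that do reach the wall as a control: when they run quickly along chords of the container, they act on the others as an external potential. An energy argument in the spirit of Jurdjevic and Quinn \cite{JQ}, together with the injectivity of the X-ray transform, shows that this control can always drive one more particle to the wall. No knowledge of the internal motion of the cluster is needed. For the drift condition we work on the natural time scale at high energy, as in \cite{RT}, and use virial identities.

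\section{Setting and main result}

Fix $d\ge2$, $N\ge2$ and a bounded connected open set $\Lambda\subset\R^d$ with $C^2$ boundary, diameter $L$ and inward unit normal $n$. Let $\delta>0$ be any number so small that the distance to $\partial\Lambda$ is $C^2$ within $2\delta$ of the boundary, and set
\[
\Lambda_\delta=\{y\in\Lambda:\operatorname{dist}(y,\partial\Lambda)<\delta\}.
\]
We write $z=(x,v)\in\bar\Lambda^N\times\R^{dN}$ for the state of the system and $r_{ij}=|x_i-x_j|$. The particles move according to
\begin{equation}\label{e:newton}
\ddot x_i=g-\sum_{j\ne i}\nabla\phi(x_i-x_j),
\end{equation}
where $\phi(x)=\phi(|x|)$ is the pair potential and $g\in\R^d$ is a constant field, possibly zero.

This motion is interrupted by \emph{kicks}. A particle is kicked whenever it touches $\partial\Lambda$. While in $\Lambda_\delta$, it is also kicked at rate $\lambda(1+|v_i|)$, where $\lambda\ge0$ is a constant. A particle kicked at $y$ receives a new velocity with density $M(y,\cdot)$, independently of everything else. Thus $\lambda=0$ is the classical sharp wall, and $\lambda>0$ is a wall that particles penetrate to a random depth.

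\begin{assumption}\label{a:phi}
One of the following holds.

\emph{Smooth case:} the function $x\mapsto\phi(|x|)$ is $C^2$ on $\R^d$, $\phi$ is not constant on $[0,L/2]$, and $\lambda=0$.

\emph{Singular case:} $\phi$ is $C^2$ on $(0,\infty)$, it tends to $+\infty$ at $0$, there are $c,C>0$ with $c\phi(r)\le-r\phi'(r)\le C\phi(r)$ for small $r$, and $\lambda>0$.
\end{assumption}

\begin{assumption}\label{a:wall}
The function $M$ is measurable, $M(y,v)\le Ce^{-|v|^2/C}$, and $M(y,v)=0$ if $y\in\partial\Lambda$ and $v\cdot n(y)\le0$. For every $V>0$, $M$ is bounded away from zero on
\[
\{y\in\partial\Lambda,\ |v|\le V,\ v\cdot n(y)\ge1/V\}\cup\{y\in\Lambda_\delta,\ |v|\le V\}.
\]
\end{assumption}

The main example is Maxwell's law $M(y,v)\propto(v\cdot n(y))_+e^{-|v|^2/2T(y)}$, with $1+|v|$ in place of $(v\cdot n)_+$ in $\Lambda_\delta$. Here $T$ is any measurable temperature profile bounded away from $0$ and $\infty$. Walls that slide tangentially, as in Couette flow, are covered as well.

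The energy and the total momentum are
\[
H(z)=\frac12\sum_i|v_i|^2+\sum_{i<j}\phi(r_{ij})-\sum_ig\cdot x_i+\text{const},\qquad p(z)=\sum_iv_i,
\]
where the constant is chosen so that the potential energy is at least $1$. The state space consists of those $z$ with $H(z)<\infty$ for which every particle on $\partial\Lambda$ moves strictly inwards. We denote by $z_t$ the right-continuous process just described and by $\cP_t$ its transition probabilities. Finally, we set $\|\psi\|=\sup_z|\psi(z)|/H(z)$.

\begin{theorem}\label{t:main}
Under Assumptions~\ref{a:phi} and~\ref{a:wall}, the kicks almost surely do not accumulate, and $(\cP_t)$ has exactly one absolutely continuous invariant probability measure $\mu_\star$. It satisfies $\mu_\star(H)<\infty$. Furthermore:
\begin{enumerate}
\item[(i)] Suppose that $g\ne0$, or that we are in the singular case with $\phi'<0$ on $(0,L]$. Then there is no other invariant probability measure, and there are $c,C>0$ such that, for all measurable $\psi$ with $\|\psi\|<\infty$,
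\[
\|\cP_t\psi-\mu_\star(\psi)\|\le Ce^{-ct}\|\psi\|.
\]
\item[(ii)] Suppose that $g=0$. Then for every $r\in(0,d-1)$ there is $C$ such that
\[
\|\cP_t(z,\cdot)-\mu_\star\|_{\mathrm{TV}}\le C\bigl(H(z)+|p(z)|^{-r}\bigr)\,t^{-r}.
\]
Every invariant probability measure is a convex combination of $\mu_\star$ and of one under which no kick ever occurs.
\end{enumerate}
\end{theorem}

\begin{remark}
The exceptional measures in (ii) do occur. An example is a Lennard-Jones cluster at rest in the interior of a large container. In such a situation there is no spectral gap, and the level sets of $H$ are not small sets.
\end{remark}

\begin{remark}
We do not treat hard spheres, partly insulated walls, or singular potentials with $\lambda=0$. In the last case a slow particle pressed against the wall can act as a mirror for a fast one, and we do not know whether energy is still dissipated. The exponent in (ii) need not be optimal: without interaction, the optimal exponent is $d$ \cite{BF}. All our constants depend on $N$.
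\end{remark}

The version of Harris' theorem that we use is \cite[Theorem~1.2]{HM}. It concerns a Markov kernel $\cP$ and a function $V\ge0$ with $\cP V\le\gamma V+K$ for some $\gamma\in(0,1)$. Suppose that $\cP(x,\cdot)\ge\alpha\nu$ whenever $V(x)\le h$, for some $\alpha>0$, some probability measure $\nu$ and some $h>2K/(1-\gamma)$. Then $\cP$ has a unique invariant probability measure, this measure integrates $V$, and $\cP^k$ converges to it geometrically in the operator norm associated with $\sup|\psi|/(1+V)$.

\section{The drift condition}

By Assumption~\ref{a:phi}, one has
\begin{equation}\label{e:virial}
c\sum_{i<j}\phi(r_{ij})-C\le-\sum_{i<j}r_{ij}\phi'(r_{ij}),\qquad\sum_{i<j}r_{ij}|\phi'(r_{ij})|\le CH .
\end{equation}
Write $e_{ij}=(x_i-x_j)/r_{ij}$. For a $C^1$ vector field $X$ on $\R^d$ we have, between kicks,
\begin{equation}\label{e:X}
\begin{split}
\frac d{dt}\sum_iX(x_i)\cdot v_i={}&\sum_i\bigl(v_i\cdot DX(x_i)v_i+g\cdot X(x_i)\bigr)\\
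&-\sum_{i<j}\phi'(r_{ij})\,e_{ij}\cdot\bigl(X(x_i)-X(x_j)\bigr).
\end{split}
\end{equation}

Given constants $A,R\ge1$ and an initial state $z$, we set
\[
E=H(z)\vee R,\qquad\theta=\frac A{\sqrt E}\wedge\inf\{t:H(z_t)>2E\}.
\]
We denote by $m(t)$ the number of velocities drawn during $(0,t]$.

\begin{lemma}\label{l:step}
There are constants $A$, $R\ge A^2$ and $C$ such that, for every $z$,
\begin{gather*}
\E\,m(\theta)\le C\sqrt E,\qquad\Prob\bigl(\theta<A/\sqrt E\bigr)\le\tfrac12,\\
\E H(z_\theta)\le H(z)-\sqrt E+C\one_{H(z)\le R}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $v^-$ and $v^+$ be the velocities of a particle before and after a kick. Let $Q^\pm$ be the sum of $|v^\pm|^2/2$ over the kicks in $(0,\theta]$, so that $H(z_\theta)=H(z)+Q^+-Q^-$. Let $m_\delta$ be the number of these kicks that take place in $\Lambda_\delta$. Constants in this proof may depend on $A$, but not on $E$ or $R$.

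\emph{The energy received.} Before time $\theta$ all speeds are at most $2\sqrt E$, so $\E m_\delta\le C$. Choose $X$ with $X=n$ on $\partial\Lambda$. Before time $\theta$, the quantity $\sum_iX(x_i)\cdot v_i$ is $O(\sqrt E)$, and its derivative is $O(E)$ by \eqref{e:virial} and \eqref{e:X}. A kick on $\partial\Lambda$ increases it by at least $n\cdot v^+$, and a kick in $\Lambda_\delta$ changes it by $O(\sqrt E)$. At most $N$ kicks occur at time $\theta$ itself. Therefore
\[
\sum_{\text{kicks on }\partial\Lambda\text{ in }(0,\theta]}1\wedge(n\cdot v^+)\le C\sqrt E\,(1+m_\delta).
\]
Whether a kick belongs to $(0,\theta]$ is known before $v^+$ is drawn. By Assumption~\ref{a:wall}, each term on the left has conditional expectation at least $c$, and $|v^+|^2$ has conditional expectation at most $C$. Hence
\begin{equation}\label{e:gain}
\E\,m(\theta)+\E Q^+\le C\sqrt E,\qquad\Prob\bigl(\theta<A/\sqrt E\bigr)\le\Prob(Q^+\ge E)\le C/\sqrt E.
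\end{equation}
To be precise, we first stop at the $k$th kick as well and then let $k\to\infty$. This also shows that the kicks do not accumulate before $\theta$.

In view of \eqref{e:gain}, the lemma follows by taking $R$ large, once we have found $A$ such that
\begin{equation}\label{e:loss}
\E Q^-/\sqrt E\to\infty\qquad\text{uniformly as }E=H(z)\to\infty.
\end{equation}

\emph{The smooth case.} The forces and the potential energy are bounded. For large $E$, some particle has speed at least $\sqrt{E/N}$. If $A>2L\sqrt N$ and $\theta=A/\sqrt E$, it reaches the wall before time $\theta$ with at least half of this speed. So $Q^-\ge E/(8N)$ with probability tending to $1$.

\emph{The singular case.} For $K\ge1$, consider the event
\[
\mathcal A_K=\bigl\{Q^+\vee Q^-\vee m(\theta)\le K\sqrt E,\ m_\delta\le K\bigr\}.
\]
We will show that $\Prob(\mathcal A_K)\le e^{-c_1}$ for $E\ge E(K)$, with $c_1>0$ independent of $K$. By Markov's inequality it follows that $\Prob(Q^->K\sqrt E)\ge1-e^{-c_1}-C/K$, which gives \eqref{e:loss}. From now on we work on $\mathcal A_K$, with $K$ fixed and $E\to\infty$. In particular, $\theta=A/\sqrt E$ and $H(z_t)=E+o(E)$.

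We first show that the potential energy is negligible on average. Let
\[
S=\sum_{i<j}(v_i-v_j)\cdot e_{ij},
\]
which is the classical analogue of the interaction Morawetz functional of \cite{CKSTT}. It is the time derivative of the convex function $\sum_{i<j}r_{ij}$ of the positions, so that between kicks
\[
\dot S\ge\sum_{i<j}(\ddot x_i-\ddot x_j)\cdot e_{ij}=-\sum_{i<k}\phi'(r_{ik})\Bigl(2+\sum_{j\ne i,k}e_{ik}\cdot(e_{ij}-e_{kj})\Bigr).
\]
Each term of the inner sum lies in $[0,2]$, because the gradient of $x\mapsto|x-x_j|$ is monotone. Since $\phi'$ is bounded above on $(0,L]$, we get $\dot S\ge2\sum_{i<k}|\phi'(r_{ik})|-C$. We also have $S=O(\sqrt E)$. By Cauchy--Schwarz, the jumps of $S$ have total size at most
\[
N\sum(|v^-|+|v^+|)\le3NK\sqrt E.
\]
It follows that $\int_0^\theta\sum_{i<j}|\phi'(r_{ij})|\,dt=O(\sqrt E)$. For every $\eps>0$, Assumption~\ref{a:phi} gives $|\phi|+r|\phi'|\le\eps|\phi'|+C_\eps$ on $(0,L]$. Consequently, for large $E$,
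\begin{equation}\label{e:kinetic}
\int_0^\theta\sum_{i<j}\bigl(|\phi(r_{ij})|+r_{ij}|\phi'(r_{ij})|\bigr)dt=o(\sqrt E),\qquad\int_0^\theta\sum_i|v_i|^2dt\ge A\sqrt E .
\end{equation}

Next, apply \eqref{e:X} to a field $X$ which vanishes on $\partial\Lambda$ and equals $x$ in a neighbourhood of $\Lambda\setminus\Lambda_\delta$. Kicks on $\partial\Lambda$ do not change $\sum_iX(x_i)\cdot v_i$. There are at most $K$ other kicks, and each changes it by $O(E^{1/4})$. Using the first part of \eqref{e:kinetic}, we obtain
\[
\int_0^\theta\sum_i|v_i|^2dt\le C_0\sqrt E+C_0\int_0^\theta\sum_i\one_{x_i\in\Lambda_\delta}|v_i|^2dt+o(\sqrt E),
\]
where $C_0$ depends only on $X$ and $N$. We choose $A=C_0+2$. The last integral is then at least $\sqrt E/C_0$. Speeds below $\eps\sqrt E$ contribute at most $NA\eps^2\sqrt E$ to it, and no speed exceeds $2\sqrt E$. So there are $\eps,c_1>0$, independent of $K$, such that
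\[
\int_0^\theta\lambda\sum_i\one_{x_i\in\Lambda_\delta,\ |v_i|\ge\eps\sqrt E}\,(1+|v_i|)\,dt\ge c_1 .
\]
The left side is the compensator of the number of kicks in $\Lambda_\delta$ with $|v^-|\ge\eps\sqrt E$. On $\mathcal A_K$ there is no such kick, since $Q^-\le K\sqrt E$. The probability that a continuous compensator reaches $c_1$ before the first point occurs is at most $e^{-c_1}$, and this proves the claim.
\end{proof}

\begin{corollary}\label{c:drift}
The kicks almost surely do not accumulate, and for all $z$ and $t\ge0$,
\begin{gather}
\E\Bigl(m(t)+\sup_{s\le t}H(z_s)+\int_0^tH(z_s)\,ds\Bigr)\le C\bigl(H(z)+t\bigr),\label{e:apriori}\\
\cP_tH\le Ce^{-t/A}H+C(1+t).\label{e:drift}
\end{gather}
Moreover, there is a stopping time $\sigma$ such that
\begin{equation}\label{e:sigma}
H(z_\sigma)\le R,\qquad\E\bigl(e^{\sigma/A}+m(\sigma)\bigr)\le CH(z).
\end{equation}
\end{corollary}

\begin{proof}
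Iterating the stopping time $\theta$ divides time into steps $[t_k,t_{k+1}]$ of length at most $1$. Set $E_k=H(z_{t_k})\vee R$. A step with $E_k=R$ has length $A/\sqrt R$ with conditional probability at least $1/2$. So the expected number of such steps with $t_k\le t$ is at most $C(1+t)$. Summing the last bound of Lemma~\ref{l:step} over the steps gives
\[
\E\sum_{k:\,t_k\le t}\sqrt{E_k}\le C\bigl(H(z)+t\bigr).
\]
In particular $t_k\to\infty$. The $k$th step contributes at most $C\sqrt{E_k}$ on average to the number of kicks, to the energy received and to $\int H\,ds$. This proves \eqref{e:apriori}.

Let $\sigma$ be the first $t_k$ with $H(z_{t_k})\le R$. The same summation gives $\E\,m(\sigma)\le CH(z)$. Since $e^{1/\sqrt E}(E-\sqrt E)\le E$, the sequence $e^{t_k/A}H(z_{t_k})$, stopped at $\sigma$, is a supermartingale. As $H\ge1$, this proves \eqref{e:sigma}.

For $t\ge1$, let $\tau\le t$ be the smaller of $\sigma$ and the first $t_k\ge t-1$. The supermartingale gives $\E H(z_\tau)\le R+e^{(1-t)/A}H(z)$. Applying \eqref{e:apriori} from time $\tau$ yields \eqref{e:drift}. For $t\le1$, \eqref{e:drift} follows directly from \eqref{e:apriori}.
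\end{proof}

\section{The minorization condition}

A \emph{contact} is the state of the system just before a kick, together with the non-empty list of particles about to be kicked. The process can be started from a contact, by performing these kicks at time $0$. Let $\cC_h$ be the set of all contacts of energy at most $h$. These sets, rather than the level sets of $H$, are our small sets.

\begin{proposition}\label{p:small}
For every $h$, there are a time $t_h>0$ and a probability measure $\nu$, with bounded density and bounded energy, with the following property. For every $t'>t_h$ there is $\alpha>0$ such that
\[
\cP_t(z,\cdot)\ge\alpha\nu\qquad\text{for all }z\in\cC_h\text{ and }t\in[t_h,t'].
\]
\end{proposition}

\subsection{Chords}

By a \emph{chord} we mean a segment $[a,b]$ with $a,b\in\partial\Lambda$, which otherwise lies in $\Lambda$ and is transversal to $\partial\Lambda$ at both ends. A chord remains a chord if its endpoints are moved slightly along $\partial\Lambda$. The next lemma is a variant of a fact used in \cite{Evans}.

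\begin{lemma}\label{l:chords}
Any two points of $\partial\Lambda$ are joined by a finite chain of chords.
\end{lemma}

\begin{proof}
Every $a\in\partial\Lambda$ is the endpoint of a chord, by Sard's theorem applied to the radial projection of $\partial\Lambda\setminus\{a\}$ from $a$. The classes of points joined by chains are therefore open, and so also closed. Suppose that there is more than one class. Take a shortest path in $\bar\Lambda$ from one class to the union of the others. It meets $\partial\Lambda$ only at its ends, so it is a segment, orthogonal to $\partial\Lambda$ at both ends. It is thus a chord, which is a contradiction.
\end{proof}

Fix disjoint chords $\ell_i=[a_i,b_i]$, $i=1,\dots,N$, for example parallel ones close to a given chord. Fix a reference motion without forces on the time interval $[0,1]$, as follows. Particle $i$ starts from a point $x_i^0\in\ell_i\cap\Lambda_\delta$ with a velocity $v_i^0$ directed towards $a_i$. It bounces at $a_i$, then at $b_i$, and at time $1$ it is on its way back to $a_i$. We choose the speeds on the three legs so that the $2N$ bounces occur at distinct times. For a set $\cU$ of states, write $\cU_u=\{(x,uv):(x,v)\in\cU\}$.

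\begin{lemma}\label{l:ift}
There is an open neighbourhood $\cU\subset\Lambda_\delta^N\times\R^{dN}$ of $(x^0,v^0)$ with the following property. For every large $u$, there are $\alpha_u>0$ and a probability measure $\nu_u$, with bounded density and bounded energy, such that $\cP_{1/u}(z,\cdot)\ge\alpha_u\nu_u$ for all $z\in\cU_u$.
\end{lemma}

\begin{proof}
Measure time in units of $1/u$, so that the forces are multiplied by $\eps=u^{-2}$. Near the reference motion, the state at time $1$ is a function $\Xi(\eps,z,w)$ of $\eps$, of the initial state, and of the $2N$ emitted velocities $w=(w_i^1,w_i^2)_{i\le N}$. This function is $C^1$, because the bounces are transversal and occur at distinct times, and the particles stay apart.

At $\eps=0$ the particles decouple. The map from $w_i^1$ to the place and time $(y,s)\in\partial\Lambda\times\R$ of the second bounce is a local diffeomorphism by transversality. So is the map $(y,s,w_i^2)\mapsto(y+(1-s)w_i^2,w_i^2)$. Hence $D_w\Xi$ is invertible at the reference motion.

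By the inverse function theorem, for all small $\eps$ and all $z$ in a fixed neighbourhood $\cU$, the map $\Xi(\eps,z,\cdot)$ sends a fixed small ball diffeomorphically onto a set containing another fixed ball, with bounded Jacobian. For fixed $u$, the density of $w$ on the first ball is bounded below by Assumption~\ref{a:wall}. The probability that no other kick occurs is bounded below as well.
\end{proof}

Proposition~\ref{p:small} is thus reduced to the following claim: for some large $u$ and some $t_h$,
\begin{equation}\label{e:reach}
\inf\bigl\{\cP_t(z,\cU_u):z\in\cC_h,\ t\in[t_h,t']\bigr\}>0\qquad\text{for every }t'>t_h .
\end{equation}

\subsection{Driving a particle to the wall}

Let $1\le k<N$. We regard $k$ particles as being under our control, and replace their effect on the remaining $N-k$ \emph{free} particles by an external potential $W$:
\begin{equation}\label{e:control}
\ddot x_j=g-\sum_{l\ne j}\nabla\phi(x_j-x_l)-\nabla W(x_j).
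\end{equation}
Here $j$ and $l$ run over the free particles, and there are no walls and no kicks. We define a compact set $\Omega$ and a family of admissible potentials as follows.

In the smooth case, $\Omega=\bar\Lambda$. The admissible potentials are
\[
W_\ell(x)=\frac k{|\ell|}\int_\ell\phi(x-y)\,dy,
\]
where $\ell$ is a chord. We call one of them $W_0$.

In the singular case, $\Omega=\Lambda\setminus\Lambda_\delta$, and we are given distinct points $y_1,\dots,y_k\in\Lambda_\delta$. The admissible potentials are
\[
W_0(x)=\sum_{i=1}^k\phi(x-y_i),\qquad W_\ell(x)=\frac1{|\ell|}\int_\ell\phi(x-y)\,dy+\sum_{i=2}^k\phi(x-y_i),
\]
where $\ell\subset\Lambda\setminus\{y_2,\dots,y_k\}$ is a segment with endpoints in $\Lambda_\delta$. The potential $W_\ell$ may only be used on closed time intervals during which no free particle lies on $\ell$.

\begin{lemma}\label{l:pump}
From every state of finite energy with all free particles in $\Omega$, there is a piecewise constant choice of admissible potentials under which some free particle leaves $\Omega$.
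\end{lemma}

\begin{proof}
Suppose not, and let $\mathcal K$ be the closure of the set of reachable states. Let $G$ be the energy of \eqref{e:control} for $W=W_0$. Along the flow of $W_0$, the function $G$ is conserved. By \eqref{e:virial}, the second derivative of $\sum_j|x_j|^2$ along this flow is at least $cG-C$ while the particles are in $\Omega$. Since they never leave $\Omega$, $G$ is bounded on $\mathcal K$, and so $\mathcal K$ is compact. By continuity, $\mathcal K$ is forward invariant under the flow of each admissible potential, as long as that potential may be used.

The set $\mathcal K_\star$ on which $G|_{\mathcal K}$ is maximal is compact and forward invariant under the flow of $W_0$. By Birkhoff's recurrence theorem, it contains a point $z$ which is recurrent for this flow. Set $D_\ell(x)=\sum_j(W_0-W_\ell)(x_j)$. Along the flow of $W_\ell$ we have $\dot G=v\cdot\nabla D_\ell(x)$. Therefore
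\begin{equation}\label{e:first}
v\cdot\nabla D_\ell(x)\le0
\end{equation}
at every point of $\mathcal K_\star$ at which $W_\ell$ may be used.

We also need a second order condition. Suppose that $D_\ell$ is constant along the $W_0$-orbit of $z$. The accelerations under $W_\ell$ and under $W_0$ differ by $\nabla D_\ell$. So along the flow of $W_\ell$ we have $\dot G=0$ and $\ddot G=|\nabla D_\ell|^2$ at $z$. Maximality then forces
\begin{equation}\label{e:second}
\nabla W_\ell(x_j)=\nabla W_0(x_j)\quad\text{at $z$, for every free particle $j$.}
\end{equation}

In the smooth case, \eqref{e:first} shows that each $D_\ell$ is non-increasing along the orbit of $z$. By recurrence it is constant, so \eqref{e:second} holds for all chords. Fix $j$ and set
\[
f(y)=\bigl(k\nabla\phi(x_j-y)-\nabla W_0(x_j)\bigr)\one_\Lambda(y).
\]
Then $f$ integrates to zero over every chord. By Sard's theorem, almost every line in a given direction meets $\bar\Lambda$ in a finite union of chords. The Fourier transform of $f$ therefore vanishes on the hyperplane orthogonal to that direction. The direction is arbitrary and $d\ge2$, so $f=0$. Thus $\nabla\phi(x_j-\cdot)$ is constant on $\Lambda$, and letting $y\to x_j$ shows that this constant is $\nabla\phi(0)=0$. The distances $|x_j-y|$ with $y\in\Lambda$ cover $(0,L/2)$, which contradicts Assumption~\ref{a:phi}.

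In the singular case, take any point of $\mathcal K_\star$ and any free particle $j$. Choose a segment in $\Lambda$ through $x_j$, with endpoints in $\Lambda_\delta$, which avoids the other free particles and the points $y_i$. Almost every direction is possible. Let $e$ be a unit vector orthogonal to it, and let $\ell$ be its translate by $-be$. As $b\downarrow0$,
\[
-e\cdot\nabla W_\ell(x_j)\ge c\inf_{r\le2b}\bigl(-r\phi'(r)\bigr)\int_{-b}^b\frac{b\,ds}{b^2+s^2}-C\longrightarrow\infty.
\]
The other components of $\nabla W_\ell(x_j)$ stay bounded, the one along $\ell$ being a boundary term. The forces on the other free particles stay bounded too. If $v_j\ne0$, we can arrange that $e\cdot v_j>0$, which contradicts \eqref{e:first}. So all velocities vanish on $\mathcal K_\star$, and $z$ is a fixed point of the flow of $W_0$. But then \eqref{e:second} applies, and it fails for small $b$.
\end{proof}

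\subsection{Proof of \eqref{e:reach} in the smooth case}

We bound probabilities from below by \emph{steering}: at each kick, we require the new velocity to lie in a ball chosen in terms of the past. In each use below, the number of kicks and the speeds are bounded above, while the radii of the balls and the normal velocities are bounded below. By Assumption~\ref{a:wall}, all the requirements are then met with a probability that is bounded below.

Let $F$ be a bound on the force acting on any particle. Consider a chord $[a,b]$ and a particle kicked at a point $y$ near $a$. We send it off with a velocity within $\eta u$ of $u(b-y)/|b-y|$, where $u$ is large and $\eta$ is small. In the time unit $1/u$ its acceleration is at most $F/u^2$. Whatever the other particles do, it therefore follows $[y,b]$ up to an error $O(\eta+u^{-2})$ in $C^1$, and next touches the wall within $O(\eta+u^{-2})$ of $b$. Since we aim afresh at each kick, these errors do not accumulate. By Lemma~\ref{l:chords} and the compactness of $\partial\Lambda$, we can bring any kicked particle to a given chord in time $O(1/u)$. We can then make it \emph{patrol} that chord, that is, run back and forth along it.

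Call a particle \emph{captured} if it has been kicked and its last kick gave it a speed larger than $L+F$. Such a particle is kicked again within one unit of time. Starting from $\cC_h$, we capture at least one particle at time $0$.

Suppose that at some stopping time, which we reset to $0$, exactly $k$ particles are captured, with $1\le k<N$, and all speeds are at most $V$. We claim that one more particle can be captured, with bounds on the time needed, on the speeds and on the probability that depend only on $V$. The stage ends as soon as a free particle touches the wall, because we can then capture it. Until this happens we proceed as follows.

During the first unit of time, we send each captured particle to patrol a fixed chord as soon as it is kicked. At time $1$, the free particles have speeds at most $V+F$, so their state lies in a fixed compact set. Leaving $\bar\Lambda$ is an open condition. By Lemma~\ref{l:pump} and compactness, there are $\eps>0$ and finitely many controls such that, from each state in this set, one of them takes a free particle to distance at least $\eps$ from $\bar\Lambda$.

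Let $s\mapsto W_{\ell(s)}$ be the appropriate control, and let $\bar x$ be the corresponding solution of \eqref{e:control}. We make all captured particles patrol $\ell(s)$, and denote their positions by $y_i(s)$. As $u\to\infty$ and $\eta\to0$,
\[
\int_1^t\Bigl(\sum_{i=1}^k\nabla\phi\bigl(\bar x_j(s)-y_i(s)\bigr)-\nabla W_{\ell(s)}\bigl(\bar x_j(s)\bigr)\Bigr)ds\longrightarrow0,
\]
uniformly over the initial states and over the duration of the control. Since $\nabla\phi$ is locally Lipschitz, Gronwall's lemma applies. For suitable $u$ and $\eta$, the free particles thus stay within $\eps/2$ of $\bar x$ until one of them touches the wall. One of them must therefore do so, and the claim is proved.

After at most $N-1$ stages, and so before a deterministic time $t_h-2$, all particles are captured. We choose new values of $u$ and $\eta$ and send particle $i$ to patrol $\ell_i$. Let $t\in[t_h,t']$. The uniform motion that is in the state $(x_i^0,uv_i^0)$ at time $t$ leaves $b_i$ at a time $s_i=t-O(1/u)$. A round trip takes at most $3L/u$, so particle $i$ leaves the vicinity of $a_i$ at some time in $[s_i-4L/u,s_i-L/u]$. On the first such departure we adjust its speed, which remains of order $u$, so that it is due at $b_i$ at time $s_i$. From there we send it off with a velocity within $\eta u$ of $uv_i^0$.

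In rescaled units, the state at time $t$ is within $O(\eta+u^{-2})$ of $(x^0,v^0)$. It therefore belongs to $\cU_u$, for a choice of $u$ and $\eta$ that does not depend on $t'$. This proves \eqref{e:reach}. \qed

\subsection{Proof of \eqref{e:reach} in the singular case}

Fix any $u$ allowed by Lemma~\ref{l:ift}. We first move all particles off $\partial\Lambda$. Extend $n$ near the boundary as the gradient of the distance to $\partial\Lambda$, and let $s>0$ be small. We realise the kicks in $\Lambda_\delta$ by two clocks per particle, of rates $\lambda$ and $\lambda|v_i|$. Starting from $z\in\cC_h$, we impose the following on $[0,s]$.
\begin{itemize}
\item For each particle that starts within $\delta/2$ of $\partial\Lambda$, the first clock rings exactly once, and does so before time $s/2$. No other clock rings.
\item Every kick of such a particle gives it a velocity within $1/4$ of $n$.
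\item Any other particle kicked at time $0$ receives a velocity within $1/4$ of $-n$.
\end{itemize}
As long as no particle has been kicked more than twice, the energy is at most $h+2N$, so speeds and forces are bounded in terms of $h$. For small $s$, a particle sent inwards then recedes from $\partial\Lambda$ at speed at least $1/2$ until time $s$, and a particle that starts further away than $\delta/2$ cannot reach $\partial\Lambda$. So there is no third kick, and our event has a probability that is bounded below. On this event, $z_s$ lies in a fixed compact subset of
\[
\mathcal Z=\{z:H(z)<\infty,\ x\in\Lambda^N,\ x_i\in\Lambda_\delta\text{ for some }i\}.
\]

A \emph{plan} is a finite list of distinct times, of particles, and of new velocities, such that the resulting trajectory does not touch $\partial\Lambda$ and each kick occurs in $\Lambda_\delta$. This trajectory depends continuously on the initial state, on the times and on the velocities. The set of pairs $(z,t)$ for which some plan leads from $z$ into $\cU_u$ at time $t$ is therefore open, and $\cP_t(z,\cU_u)$ is locally bounded below on it. We show that, for each $z\in\mathcal Z$, the set of such $t$ is non-empty, and that with any time it contains all later times. Then \eqref{e:reach} follows by compactness.

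Plans allow two operations, both to arbitrary accuracy. First, a particle in $\Lambda_\delta$ can be held in place, by frequently resetting its velocity to zero. Second, it can be moved in an arbitrarily short time to any unoccupied point of $\Lambda_\delta$. To see this, join both points to their nearest boundary points, apply Lemma~\ref{l:chords}, and push the vertices slightly inwards. This gives a polygonal line in $\Lambda$ with vertices in $\Lambda_\delta$. After a small perturbation it avoids the other particles, so the forces along it are bounded, and it can be followed at high speed.

Suppose that exactly $k$ particles are in $\Lambda_\delta$, at $y_1,\dots,y_k$, with $1\le k<N$. Take a control given by Lemma~\ref{l:pump}, stopped just after a free particle has entered $\Lambda_\delta$. We hold the particles at $y_2,\dots,y_k$. We hold the remaining one at $y_1$ while $W_0$ is in use, and make it patrol $\ell$ at high speed while $W_\ell$ is in use. At the end we return it to $y_1$. Mutual distances stay bounded below, so the same application of Gronwall's lemma shows that the free particles follow \eqref{e:control} as closely as we wish. At least $k+1$ particles are now in $\Lambda_\delta$.

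By induction, we reach a state with all particles in $\Lambda_\delta$. From any such state, and in particular from $\cU_u$, we can be in $\cU_u$ at any prescribed later time. We move the particles one by one close to the points $x_i^0$, hold them there, and set their velocities at the last moment. This completes the proof of \eqref{e:reach} and of Proposition~\ref{p:small}. \qed

\section{Proof of main theorem}

We first note that $\cP_t$ preserves absolute continuity. The flow of \eqref{e:newton} preserves Lebesgue measure. Flowing out of the hypersurface $\{x_i\in\partial\Lambda\}$ for a variable time defines a $C^1$ map with Jacobian $|v_i\cdot n(x_i)|$. So, for an absolutely continuous initial law, the first kick almost surely involves a single particle. Its time and the corresponding contact have a joint density, with respect to surface measure if the kick occurs on $\partial\Lambda$. Drawing the new velocity preserves this property. The state at any fixed time between the first and the second kick therefore has a density, and we conclude by induction on the number of kicks.

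In both cases below, $\mu_\star$ is the limit in total variation of $\nu\cP_t$, with $\nu$ as in Proposition~\ref{p:small}. It is thus absolutely continuous, and $\mu_\star(H)<\infty$ by \eqref{e:apriori}. We call a maximal time interval without kicks a \emph{flight}.

\subsection{Bounded flights}

Under the assumptions of (i), the length of a flight is bounded by a constant $\bar t$. Indeed, if $g\ne0$, the centre of mass has constant non-zero acceleration. Otherwise the second derivative of $\sum_i|x_i|^2$ is at least $-2\sum_{i<j}r_{ij}\phi'(r_{ij})\ge c>0$.

By \eqref{e:drift}, there are $t_0$ and $K$ with $\cP_{t_0}H\le H/2+K$. Hence $\cP_{kt_0}H\le H/2+2K$ for all $k\ge1$. Fix $h>8K$. From any state with $H\le h$, the process reaches $\cC_h$ by time $\bar t$. Choose $k$ with $kt_0\ge t_h+\bar t$. Proposition~\ref{p:small} and the strong Markov property give $\cP_{kt_0}(z,\cdot)\ge\alpha\nu$ whenever $H(z)\le h$.

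Harris' theorem now applies to $\cP_{kt_0}$ with $V=H$. The unique invariant measure of $\cP_{kt_0}$ is invariant for every $\cP_t$, since these operators commute. The exponential bound extends to all times by \eqref{e:drift}. This proves (i).

\subsection{Unbounded flights}

Let $g=0$. During a flight the total momentum $p$ is conserved, and the centre of mass stays in the convex hull of $\bar\Lambda$. A flight therefore lasts at most $NL/|p|$. Just after a kick, $p$ has a bounded conditional density by Assumption~\ref{a:wall}. So, whatever the contact from which it starts,
\begin{equation}\label{e:flight}
\Prob(\text{the flight is longer than }t)\le Ct^{-d}.
\end{equation}

Start the process from a contact $z$, and let $\rho_s$ be the time of the first contact in $\cC_R$ after time $s$. We claim that, for $t\ge1$,
\begin{equation}\label{e:return}
\Prob(\rho_s>s+t)\le C\bigl(H(z)+s\bigr)t^{-d}.
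\end{equation}
Indeed, let $\sigma$ be the stopping time of \eqref{e:sigma} for the process restarted at time $s$. The flight in progress at time $s+\sigma$ ends in $\cC_R$. By Corollary~\ref{c:drift}, both $\E e^{\sigma/A}$ and $\E\,m(s+\sigma)$ are at most $C(H(z)+s)$. Whether a flight begins by time $s+\sigma$ is known before its initial velocities are drawn. We can therefore sum \eqref{e:flight} over these flights, and \eqref{e:return} follows.

We now use Nummelin's splitting \cite{Num}. Apply Proposition~\ref{p:small} with $h=R$ and $t'=t_R+1$. At a contact $z\in\cC_R$, draw an independent $U$, uniform on $[t_R,t_R+1]$, and run the process for a time $U$. Then declare a success with probability $\alpha\,d\nu/d\cP_U(z,\cdot)$, evaluated at the state reached. Given $U$ and the past up to the contact, success has probability $\alpha$, and on success the state has law $\nu$. We repeat this procedure at the next contact in $\cC_R$.

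Let $S$ be the time of the first success. By \eqref{e:return}, the time between two attempts has uniformly bounded conditional moments of every order $q<d$. The number of attempts is geometric. By Minkowski's inequality, $\E S^q$ is therefore bounded uniformly over initial contacts in $\cC_R$. For a general initial state we add the first flight and use \eqref{e:return} with $s=0$, which gives
\begin{equation}\label{e:S}
\E_zS^q\le C_q\bigl(H(z)+|p(z)|^{-q}\bigr),\qquad0<q<d.
\end{equation}
Since $\nu$ has bounded density and bounded energy, $\E_\nu S^q<\infty$ for $q<d$. The law of $S$ has a density, because of the last uniform variable.

After each success the process restarts with law $\nu$, independently of the success times so far. Under $\Prob_\nu$, these times form a renewal process. Given that its age at time $t$ is $a$, the law of $z_t$ is $\Prob_\nu(z_a\in\cdot\mid S>a)$. We use the following classical result \cite[Chapter~10]{Tho}. If the increments of a renewal process have a density and a finite moment of order $r+1$, with $r>0$, then the law of its age at time $t$ converges in total variation, with an error $O(t^{-r})$. Hence there is a probability measure $\mu_\star$, necessarily invariant, such that
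\[
\|\nu\cP_t-\mu_\star\|_{\mathrm{TV}}\le C_r\,t^{-r},\qquad0<r<d-1.
\]
Conditioning on $S$, we obtain
\[
\|\cP_t(z,\cdot)-\mu_\star\|_{\mathrm{TV}}\le C_r(t/2)^{-r}+2\,\Prob_z(S>t/2).
\]
Together with \eqref{e:S}, this is the bound in (ii). The same argument gives convergence to $\mu_\star$ from every contact.

Finally, let $\mu$ be an invariant probability measure, and let $a$ be the probability under $\Prob_\mu$ that a kick ever occurs. By the strong Markov property, the law of $z_t$ restricted to this event converges in total variation to $a\mu_\star$. Hence $\mu-a\mu_\star$ is a non-negative invariant measure. Under $\mu_\star$ we have $p\ne0$ almost surely, so a kick is certain. It follows that no kick occurs under $\mu-a\mu_\star$. In particular, this measure is carried by the Lebesgue null set $\{p=0\}$, so $\mu_\star$ is the only absolutely continuous invariant probability measure. The proof of Theorem~\ref{t:main} is complete. \qed

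\begin{thebibliography}{CKSTT04}

\bibitem[AG11]{AG} K.~Aoki and F.~Golse. On the speed of approach to equilibrium for a collisionless gas. \emph{Kinet. Relat. Models} 4 (2011).

\bibitem[BF22]{BF} A.~Bernou and N.~Fournier. A coupling approach for the convergence to equilibrium for a collisionless gas. \emph{Ann. Appl. Probab.} 32 (2022).

\bibitem[BLR00]{BLR} F.~Bonetto, J.~L.~Lebowitz and L.~Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}, Imperial College Press, 2000.

\bibitem[CKSTT04]{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem[CEHR18]{CEHR} N.~Cuneo, J.-P.~Eckmann, M.~Hairer and L.~Rey-Bellet. Non-equilibrium steady states for networks of oscillators. \emph{Electron. J. Probab.} 23 (2018), no.~55.

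\bibitem[EPR99]{EPR} J.-P.~Eckmann, C.-A.~Pillet and L.~Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. \emph{Comm. Math. Phys.} 201 (1999).

\bibitem[Eva01]{Evans} S.~N.~Evans. Stochastic billiards on general tables. \emph{Ann. Appl. Probab.} 11 (2001).

\bibitem[GKI85]{GKI} S.~Goldstein, C.~Kipnis and N.~Ianiro. Stationary states for a mechanical system with stochastic boundary conditions. \emph{J. Stat. Phys.} 41 (1985).

\bibitem[GLP81]{GLP} S.~Goldstein, J.~L.~Lebowitz and E.~Presutti. Mechanical system with stochastic boundaries. In \emph{Random Fields (Esztergom, 1979)}, Colloq. Math. Soc. J\'anos Bolyai 27, North-Holland, 1981.

\bibitem[HM11]{HM} M.~Hairer and J.~C.~Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Progr. Probab. 63, Birkh\"auser, 2011.

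\bibitem[HeM19]{HeM} D.~P.~Herzog and J.~C.~Mattingly. Ergodicity and Lyapunov functions for Langevin dynamics with singular potentials. \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem[JQ78]{JQ} V.~Jurdjevic and J.~P.~Quinn. Controllability and stability. \emph{J. Differential Equations} 28 (1978).

\bibitem[LM20]{LM} Y.~Lu and J.~C.~Mattingly. Geometric ergodicity of Langevin dynamics with Coulomb interactions. \emph{Nonlinearity} 33 (2020).

\bibitem[Num84]{Num} E.~Nummelin. \emph{General Irreducible Markov Chains and Non-Negative Operators}. Cambridge University Press, 1984.

\bibitem[RT02]{RT} L.~Rey-Bellet and L.~E.~Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. \emph{Comm. Math. Phys.} 225 (2002).

\bibitem[Tho00]{Tho} H.~Thorisson. \emph{Coupling, Stationarity, and Regeneration}. Springer, 2000.

\end{thebibliography}

\end{document}
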